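\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title[Symmetric algebras of period four]{On centers and deformations of symmetric algebras of period four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $A$ be a finite dimensional algebra over $\C$ which is symmetric, i.e. carries a trace $\tau$ such that the form $\tau(xy)$ is nondegenerate. We say that $A$ has \emph{period four} if its fourth syzygy as a bimodule is isomorphic to $A$. Every symmetric Jacobian algebra of a quiver with potential has this property (cf. \cite{La1}). Examples are the centrally extended preprojective algebras of \cite{ER}, the contraction algebras of smooth threefold flops, and the weighted surface algebras of \cite{ES}.

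The paper \cite{ELR} shows, case by case and with the help of a computer, that the center $Z$ and the trace space $A/[A,A]$ of a generic centrally extended preprojective algebra keep their dimension when the algebra is deformed to a semisimple one. Such flatness was conjectured for contraction algebras in \cite{HT}, and \cite{JS} conjectured that these algebras are unobstructed. Both statements were recently proved in \cite{KP} (for one flopping curve) and in \cite{Bi} (for several). All these proofs count roots in an ADE root system and compare $A$ with a semisimple algebra. In general neither is available.

The purpose of this paper is to show that symmetry and periodicity alone are responsible for these facts. Namely, for \emph{every} symmetric algebra of period four, we prove that the center, the trace space, and all cyclic homology groups are flat in any deformation within the class of symmetric algebras. We prove that such deformations are unobstructed, which is an analog of the Bogomolov--Tian--Todorov theorem, and that they again have period four. This contrasts with the counterexample to the periodicity conjecture in \cite{En}, which is a nonsymmetric deformation of such an algebra.

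We also determine the versal deformation. It turns out that $A$ is always defined by a potential $W$, and that its symmetric deformations are obtained by adding to $W$ elements of $A/[A,A]$. The existence of $W$ is a finite dimensional counterpart of the theorems of \cite{Bo,VdB} on Calabi--Yau algebras. Related results, in which a Calabi--Yau structure or the vanishing of an obstruction to it is a hypothesis, are in \cite{KL,JM}.

The proof rests on a study of the Connes operator $B$. We show that in degree $4l+1$ it is a linear function of $l$, and count the values of $l$ modulo a large prime $p$ at which its rank drops. Linearity bounds this number from above, the Frobenius map bounds it from below, and the two bounds meet. This use of Frobenius goes back to \cite{DI}, and in the noncommutative setting to \cite{Ka,PVV,Ma}. The passage from one order of a deformation to the next follows the idea of \cite{Ra}. We make no claim about longer periods.

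\section{Preliminaries and first results}

\subsection{Preliminaries}

The questions we consider are Morita invariant and compatible with products. So we assume throughout that $A$ is symmetric of period four, basic, indecomposable, and different from $\C$. Write $A=R\oplus J$, where $J$ is the radical and $R$ is spanned by primitive idempotents $e_1,\dots,e_r$. The center $Z$ is local, and the socle of $A$ lies in $J$. A trace vanishing on $J$ will be called a \emph{character}. Adding a character to a nondegenerate trace leaves it nondegenerate.

A \emph{deformation} of $A$ is a finite free algebra $\cA$ over a complete Noetherian local $\C$-algebra $O$ with residue field $\C$, whose special fiber is identified with $A$. It is \emph{symmetric} if it has a nondegenerate $O$-linear trace. Hochschild and cyclic homology, and the duals $(-)^\vee$, are taken over $O$. We set $O_m=\C[\eps]/(\eps^m)$.

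A class $\eta\in HH^4(\cA)$ is a \emph{periodicity class} if the fiber $K$ of $\eta:\cA\to\cA[4]$ is represented by a complex of finitely generated projective bimodules in homological degrees $0,\dots,3$. The algebra $A$ has such a class, and we say that a symmetric deformation has period four if it has one. The cap product $\eta:HH_{i+4}\to HH_i$ is then bijective for $i\ge1$ and injective for $i=0$.

A class $y\in HH^*$ acts on $HH_*$ by cap product and by the Lie derivative $L_y$, and
\begin{equation}\label{calc}
L_y=[B,y],\qquad [L_y,y']=\pm[y,y'],
\end{equation}
where the last bracket is that of Gerstenhaber. The same holds on $HH_*^\vee$, where we keep the letter $B$ for the transposed operator. Note that $HH_0^\vee$ is the space of traces, and $y\mapsto y\tau$ is an isomorphism $HH^i\to HH_i^\vee$.

\begin{lemma}\label{lin}
Let $\eta$ be a periodicity class with $[\eta,\eta]=0$, and let $l\ge0$. Then the operator $P_l:=\eta^lB\eta^{-l}:HH_1\to HH_2$ equals $P_0+lP'$, where $P'=-L_\eta\eta^{-1}$. On $HH_3$ one has $\eta^lB\eta^{-l}=(l+1)B$.
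\end{lemma}

\begin{proof}
By \eqref{calc}, $L_\eta$ commutes with $\eta$, so $[B,\eta^l]=lL_\eta\eta^{l-1}$. This gives the first formula. If $v\in HH_3$ then $\eta v=0$, so $\eta^{l+1}B\eta^{-l}v=-(l+1)L_\eta v=(l+1)\eta Bv$. It remains to recall that $\eta$ is injective on $HH_4$.
\end{proof}

For a pencil of matrices $P_x=P_0+xP'$ of generic rank $\rho$, let $b(x)$ be the monic greatest common divisor of its minors of size $\rho$, and let $e=\deg b\le\rho$. At any point, the drop in rank is at most the order of vanishing of $b$. If $e=\rho$, then by Kronecker's classification the pencil is the sum of a zero pencil and a pencil $x-M$, where $M$ is a square matrix. In this case $P'$ and all $P_\lambda$ with $b(\lambda)\ne0$ have the same kernel and the same image, and this image contains the image of every $P_\lambda$.

Let $I,S,B$ be the maps in the Connes exact sequence, and let $\Cyc_i$ be the image of $HC^-_i\to HH_i$. By Goodwillie's theorem \cite{Go}, $HP_*(A)=HP_*(R)$. Therefore for the algebra $A$ we have
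\begin{equation}\label{good}
\Cyc_0=R,\qquad \Cyc_i=B(HC_{i-1})\quad (i>0).
\end{equation}

\subsection{Bars}

Let $T=\bigoplus_{i\in\Z}T_i$ be the homology of a mixed complex over a field, with $\dim T_i<\infty$. Homotopy transfer gives a differential $\partial=\sum_{j\ge1}\partial_j$ on $T$, where $\partial_j$ has degree $2j-1$ and $\partial_1=B$. Then $\Cyc_i$ is the space of leading terms of the cycles in $\prod_{j\ge 0}T_{i+2j}$.

Consider the spectral sequence of the filtration by degree. We record its differential from degree $i$ to degree $j$, if it has rank $n$, as $n$ \emph{bars} $[i,j]$; here $j-i$ is odd and positive. We record $E_\infty$ in degree $i$, if it has dimension $n$, as $n$ \emph{isolated points} at $i$. Thus $\dim T_i$ is the number of endpoints of bars and isolated points at $i$, and the codimension of $\Cyc_i$ is the number of bars starting at $i$. The rank of $\partial$ on the subquotient $T_a\oplus\dots\oplus T_c$ is the number of bars contained in $[a,c]$. By \eqref{good}, the only isolated points of the Hochschild complex $C(A)$ are $r$ points at $0$.

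Let $\cS=D^b(A)/{\rm Perf}(A)$ be the dg singularity category, and from now on let $T_i=HH_{i+1}(\cS)$. The algebra $HH^*(A)$ acts on $T$, and periodicity classes act invertibly. Let $s$ be the corank of the Cartan matrix of $A$.

\begin{lemma}\label{T}
(i) For $i\ge1$ we have $T_i=HH_i(A)$, with the same subspace $\Cyc_i$, and $T_{-1-i}=HH_i(A)^\vee$. The space $T_{-1}$ is a quotient of $HH_0(A)^\vee$. These maps are compatible with $B$ and with even classes in $HH^*(A)$.

(ii) No bar of $T$ contains both $-1$ and $0$. There are $s$ isolated points at $0$, $s$ at $-1$, and no others.

(iii) In the quotient complex $T_{<0}=\bigoplus_{i<0}T_i$, every trace vanishing on $R$ is a boundary, and every cycle is the sum of a boundary and a character.
\end{lemma}

\begin{proof}
The pairing between ${\rm Perf}(A)$ and $D^b(A)$ identifies the mixed complex of $D^b(A)$ with $C(A)^\vee$; this is Koszul duality (\cite[Appendix D]{VdB}, \cite{WAK}). By the localization theorem \cite{Ke}, $C(\cS)[-1]$ is the fiber of the resulting map $C(A)\to C(A)^\vee$. For degree reasons this map is determined by the form $(a,b)\mapsto{\rm Tr}(x\mapsto axb)$ on $HH_0$. This form vanishes on $J$, and is given on $R$ by the Cartan matrix. Write $C(A)\simeq R\oplus\overline C$. Then
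$$
C(\cS)[-1]\simeq\overline C\oplus\C^s\oplus(\overline C^\vee\oplus\C^s)[-1].
$$
Since $HP_*(\overline C)=0$, all the assertions follow.
\end{proof}

\subsection{Interpolation in the degree}

Fix a periodicity class $\eta$. By \cite[Section 11]{KS} and \cite{DTT}, in characteristic zero the Hochschild cochains and chains of a dg algebra form a homotopy calculus. So after replacing them by quasi-isomorphic complexes, we may assume that the calculus identities, in particular \eqref{calc}, hold on the level of chains. Apply this to $\cS$. We obtain a mixed complex $M$ with homology $T$, and a chain map $\eta$ on it such that $[[B,\eta],\eta]$ commutes with $\eta$. Being a differential operator with respect to $\eta$, $B$ extends to $M[\eta^{-1}]$, which has the same homology. Set
$$
B(x)=B+x\,\eta^{-1}[B,\eta]+\binom{x}{2}\eta^{-2}[[B,\eta],\eta].
$$
For integer $x$ this is $\eta^{-x}B\eta^x$. Hence $B(x)$ makes $M[\eta^{-1}]$ a mixed complex for all $x$. Transferring along a contraction which is linear over the graded field $\C[\eta^{\pm1}]$, we get a differential $\partial(x)=\sum\partial_j(x)$ on $T$. Each $\partial_j(x)$ is polynomial in $x$, the degree of $\partial_1(x)$ is at most $2$, and
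\begin{equation}\label{shift}
\partial(0)=\partial,\qquad \eta^{-1}\partial(x)\eta=\partial(x+1).
\end{equation}
We call the bars of $\partial(x)$ over $\C(x)$ \emph{generic}, and those of $\partial(0)$ \emph{special}. By \eqref{shift}, the set of generic bars is invariant under translation by $4$.

\begin{proposition}\label{bars}
(i) The generic and special bars coincide far from the origin, and there are no generic isolated points.

(ii) Every generic bar which contains $-1$ and $0$ equals $[-1,0]$.
\end{proposition}

\begin{proof}
Let $n(a,c)$ and $n_0(a,c)$ be the numbers of generic and special bars contained in $[a,c]$. These are ranks of a matrix and of its specialization, so $n_0\le n$. By \eqref{shift}, equality holds if $c-a$ is fixed and $|a|$ is large.

The lengths of generic bars are bounded by some $N$. So for $a\gg0$, the generic bars starting at $a$ are exactly the special bars of length $\le N$ starting at $a$. Since $n_0\le n$, no other special bars start there. By Lemma \ref{T}(ii), only finitely many of the remaining special bars reach positive degrees. So the two sets of bars agree near $+\infty$, and similarly near $-\infty$. There are no special isolated points in these regions, and (i) follows by periodicity.

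Let $s_+$ and $s_-$ be the numbers of generic bars containing $-1,0$ whose right end is even, respectively odd. For $c\gg0$, compute the sums $\sum_{i=0}^c(\pm1)^i\dim T_i$ from both sets of bars. Using Lemma \ref{T}(ii), we get
$$
s_+-s_-=s,\qquad 2n(0,c)+s_++s_-=2n_0(0,c)+s.
$$
Hence $s_-=0$, $s_+=s$, and $n(0,c)=n_0(0,c)$. So the number of generic bars starting at $0$ is
$$
n(0,c)-n(1,c)\le n_0(0,c)-n_0(1,c)=\dim T_0-s.
$$
Thus at least $s$ generic bars end at $0$, i.e. all generic bars containing $-1,0$ end at $0$. The mirror argument shows that they all start at $-1$.
\end{proof}

\begin{corollary}\label{short}
Every generic bar with an even right end has length $1$. For large even $i$, $\Cyc_i=B(HH_{i-1}(A))$.
\end{corollary}

\begin{proof}
Up to translation by $4$, a generic bar is $[-1,0]$ or lies in $[0,3]$. So if its right end is even, it is $[-1,0]$ or $[1,2]$. The second statement now follows from Proposition \ref{bars}(i).
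\end{proof}

\subsection{The choice of the periodicity class}

\begin{proposition}\label{eta}
There is a periodicity class $\eta$ of $A$ such that $[\eta,\eta]=0$, and $B(\eta^lf)=0$ for all $l\ge0$ and all traces $f$ vanishing on $R$. In particular, $\eta B(HH_3)\subset R\subset HH_0$. Moreover, the $Z$-module $HH_3(A)$ is generated by an element killed by $B$.
\end{proposition}

\begin{proof}
Start with any $\eta$. By Lemma \ref{T}(ii), on $T_{-1}$ we have $\partial_1(x)=xD+x^2\Theta$ for some operators $D,\Theta$. Let $f$ be a trace vanishing on $R$. By Lemma \ref{T}(iii), in the complex $T_{<0}[x]$ it is homologous to $xw$, where $w$ is a cycle. Applying the same statement to $w$, and then once more, we find characters $\chi,\chi'$ such that $f$ is homologous to $x\chi+x^2\chi'$ modulo $x^3$. The component of $\partial(x)$ with values in $T_0$ vanishes on the boundaries of $T_{<0}[x]$. Hence $\partial_1(x)f\equiv x^2D\chi$ modulo $x^3$, and therefore
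\begin{equation}\label{quad}
\partial_1(x)f=x^2D\chi.
\end{equation}

Take for $f$ a nondegenerate trace $\tau$ vanishing on $R$. Then $\chi=\gamma\tau$, where $\gamma$ is central and lies in the socle, so $\gamma^2=0$. Let $\eta_1=(1-\gamma)\eta$. Then $\eta_1^l\tau=\eta^l(\tau-l\chi)$, so
$$
\eta_1^{-l}B(\eta_1^l\tau)=(1+l\gamma)\,\partial_1(l)(\tau-l\chi)=-l^3(1+l\gamma)\Theta\chi.
$$
But by \eqref{quad} for $\eta_1$, the left side is $l^2$ times a constant. So it is zero.

Replace $\eta$ by $\eta_1$. Then $B(\eta^l\tau)=0$ in $T$ for all $l\in\Z$. In particular $[[B,\eta],\eta]\tau=0$, so $[\eta,\eta]=0$. Thus $\Theta=0$, and \eqref{quad} gives $\partial_1(x)f=0$ for all $f$ vanishing on $R$. Finally, $\tau$ generates the $Z$-module $T_{-1}$, so $\eta^{-1}\tau$ generates $T_3=HH_3(A)$.
\end{proof}

We fix such a class $\eta$ for the rest of the paper.

\section{The main theorem}

\begin{theorem}\label{main}
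Let $A$ be a symmetric algebra of period four, and $\cA$ a symmetric deformation of $A$ over $O$.

(i) The center of $\cA$, the trace space $\cA/[\cA,\cA]$, and all the groups $HC_i(\cA)$ are free $O$-modules, and their formation commutes with base change.

(ii) $\cA$ has period four.

(iii) Symmetric deformations of $A$ are unobstructed: for any surjection $O'\to O$, $\cA$ lifts to a symmetric deformation over $O'$.
\end{theorem}

We will deduce Theorem \ref{main} in Section 4 from the following theorem, and from the bounds which prove it.

\begin{theorem}\label{connes}
(i) The operators $P_l:HH_1(A)\to HH_2(A)$, $l\ge0$, and the operator $P'$ all have the same kernel and the same image.

(ii) For odd $i$, the map $I:HH_i(A)\to HC_i(A)$ is surjective, and the map $B:HC_i(A)\to HH_{i+1}(A)$ is injective.
\end{theorem}

\subsection{Reduction modulo $p$}\label{red}

With a view to Section 4, let $\cA$ be any deformation of $A$ over $O_m$ which has a periodicity class $\eta$ with $[\eta,\eta]=0$. Assume that for some $L$ and all even $i$,
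\begin{equation}\label{hyp}
\Cyc_i=B(HC_{i-1})\ \text{ if } i>0,\qquad \Cyc_i=B(HH_{i-1})\ \text{ if } i\ge L.
\end{equation}
For $\cA=A$ this holds by \eqref{good} and Corollary \ref{short}. Regard $P_x$ as a pencil of $\C$-linear maps, let $\rho,b,e$ be its invariants, and let $\sigma$ be the rank over $\C$ of $B:HH_3\to HH_4$. Increase $L$ so that $4l+2<L$ for every integer root $l\ge0$ of $b$.

Fix $j\ge1$. Choose a finitely generated subring $\oo\subset\C$ over which $\cA$, $e_i$, $\eta$ and $K$ are defined. By localizing $\oo$ we can make any finite list of finitely generated modules free. We do so for the homology groups and cokernels which occur below in degrees bounded independently of $p$. By periodicity, all $HH_i$ are then free over $\oo$, so Lemma \ref{lin} holds over $\oo$. We also arrange that the nonzero roots of $b$ are units of $\oo$, and that $b$ is an $\oo[x]$-linear combination of the minors of size $\rho$.

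By \cite{Ca}, $\oo$ embeds into $\Z_p$ for infinitely many primes $p$. Take such a $p$, large compared to $j,L,m$. Let $Y$ be the Hochschild complex of the resulting algebra over $\Z_p[\eps]/(\eps^m)$. In Subsections \ref{red}--\ref{upp}, homology groups refer to $Y$. For even $i\ge0$, let $F^i\subset HP_0$ be the image of $HC_i^-$. Then
$$
F^0=HP_0,\qquad F^i/F^{i+2}=\Cyc_i/B(HC_{i-1}).
$$
Let $g(n)$ be the minimal number of generators of the $\Z_p$-module $F^0/F^n$. Recall that for finitely generated $\Z_p$-modules, the number of generators is subadditive in extensions and does not increase on passing to a subquotient.

\subsection{The lower bound}

In this subsection $m=1$, and $A$ stands for its model over $\Z_p$. We view mixed complexes as complexes with an action of the circle $\mathbb T$, so that $HP_*=\pi_*Y^{t\mathbb T}$. Let $C_p\subset\mathbb T$ be the subgroup of order $p$. We have
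\begin{equation}\label{NS}
Y^{t\mathbb T}=(Y^{tC_p})^{h(\mathbb T/C_p)},\qquad Y^{tC_p}=Y^{t\mathbb T}/p,
\end{equation}
by \cite[Lemmas II.4.2 and IV.4.12]{NS}; note that $Y^{t\mathbb T}$ is $p$-complete. The same holds for the canonical truncations $Y_{\ge n}$. All these Tate constructions are $2$-periodic, and we identify their even homotopy groups with $\pi_0$.

For a complex of bimodules $N$, the group $C_p$ acts by rotation on the Hochschild complex $C(A,N^{\otimes_Ap})$, where the tensor product is derived. Set
$$
\Phi(N)=C(A,N^{\otimes_Ap})^{tC_p}.
$$
This functor is exact (see the proof of \cite[Proposition III.1.1]{NS}), and $\Phi(A)=Y^{tC_p}$. The Frobenius of topological Hochschild homology with coefficients \cite[Theorem 6.31]{KMN}, followed by linearization, is a natural map
$$
\varphi:THH(A,N)\to\Phi(N),
$$
where $THH$ is $p$-completed. We use three standard facts.
\begin{enumerate}
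\item For $N=A$, the map $\varphi$ is equivariant with respect to the isomorphism $\mathbb T\cong\mathbb T/C_p$ \cite{NS}.
\item For $N=A\otimes A$, we have $\Phi(N)=(A^{\otimes p})^{tC_p}$, and $\varphi$ is given on $\pi_0$ by $a\mapsto a^{\otimes p}$. It identifies $\pi_0\Phi(N)$ with $A/p$, while $\pi_1\Phi(N)=0$.
\item $\pi_iTHH(\Z_p)=0$ for $0<i<2p-1$ (B\"okstedt). So if $N$ lies in nonnegative degrees, then $\pi_iTHH(A,N)=HH_i(A,N)$ for $i<2p-1$.
\end{enumerate}

\begin{proposition}\label{low}
One has $g(4jp)\ge r+\sum_{l=0}^{j-1}\rk P_l+(j-1)\sigma$.
\end{proposition}

\begin{proof}
Let $N$ be the fiber of $\eta^j:A\to A[4j]$. It is a complex of projective bimodules in degrees $0,\dots,4j-1$. The groups $HH_i(A,N)$ are torsion free, and equal $HH_i$ for $i\le4j-2$. Filter $N$ by its terms. By (2), in the resulting spectral sequence for $\Phi(N)$ the odd rows of $E^2$ vanish, and the even rows are $HH_*(A,N)/p$. By (3), all these classes come from $\pi_*THH(A,N)$, up to periodicity. So the spectral sequence degenerates, and $\varphi$ gives an isomorphism
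$$
\bigoplus_{i\ \rm even}HH_i(A,N)/p\ \cong\ \pi_0\Phi(N).
$$
Let $U$ be the subspace spanned by the idempotents and by $B(HH_{i-1})$ for even $i\le4j-2$. Its dimension is the right side of the desired inequality.

The image of $U$ in $\pi_0Y^{tC_p}$ lies in the image of $HP_0$. For the idempotents this follows by naturality from the case of the algebra $\Z_p^r$. For the other classes, (1) shows that $\varphi(Bv)$ lies in the image of the Connes operator of $\mathbb T/C_p$. This operator factors through the homotopy fixed points, so \eqref{NS} applies.

Let $n=4jp$. The $p$-th tensor power of $\eta^j$ gives a $C_p$-equivariant map $\Sigma:Y\to Y[n]$, which acts on homology by $\eta^{jp}$. By exactness, the fiber of $\Sigma^{tC_p}$ is $\Phi(N)$. The cone of the restriction $Y_{\ge n}\to Y[n]$ is $E[n]$, where $E=HH_0/\eta HH_4$ is a free $\Z_p$-module with trivial action. So $\pi_1E^{tC_p}=0$, and the map $(Y_{\ge n})^{tC_p}\to Y[n]^{tC_p}$ is surjective on $\pi_1$ and injective on $\pi_0$. The first property shows that $\pi_0\Phi(N)$ embeds into $\pi_0Y^{tC_p}$. The second shows that it has zero intersection with the image of $\pi_0(Y_{\ge n})^{tC_p}$, which contains the image of $F^n$. Thus $U$ is a subquotient of $F^0/F^n$.
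\end{proof}

The map $\Sigma$ has one more consequence.

\begin{lemma}\label{per}
One has $\eta^p\Cyc_{4p+2}\subset B(HH_1)+pHH_2$.
\end{lemma}

\begin{proof}
An element $y\in\Cyc_{4p+2}$ is, modulo $p$, the leading term of a class in $\pi_0(Y_{\ge4p+2})^{tC_p}$. Applying $\Sigma$ for $j=1$, we get a class in $\pi_0(Y_{\ge2})^{tC_p}$ with leading term $\eta^py$. By \eqref{NS}, this means that $\eta^py$ reduces to an element of $\Cyc_2(Y/p)$.

Over $\C$ we have $\Cyc_2=B(HC_1)=B(HH_1)$. So there is a number $c$ such that every class in $HH_2$ which can be extended for $c$ steps to a negative cyclic cycle lies in $B(HH_1)$. This is a statement about a finite complex, so by the choice of $\oo$ it remains true modulo $p$.
\end{proof}

\subsection{The upper bound}\label{upp}

Now $m$ is arbitrary.

\begin{proposition}\label{up}
The number of generators of $F^i/F^{i+2}$ is at most

(a) $\dim_\C HH_0(\cA)$ if $i=0$, and $r$ if moreover $m=1$;

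(b) $0$ if $0<i<L$;

(c) the multiplicity of $l$ as a root of $b$ modulo $p$, if $i=4l+2$;

(d) $\sigma$ if $i=4l>0$ and $p\mid l$, and $0$ if $i=4l$ and $p\nmid l$.
\end{proposition}

\begin{proof}
The formation of $\Cyc_i$ commutes with extensions of fields, so \eqref{hyp} holds over $\mathbb Q_p$, as does \eqref{good} when $m=1$. This gives (a). It also gives (b), since $HH_i/B(HC_{i-1})$ is free for $i<L$.

For $i\ge L$, it shows that $F^i/F^{i+2}$ is a subquotient of the torsion of $HH_i/B(HH_{i-1})$. The number of generators of this torsion is the drop in the rank of $B$ on reduction modulo $p$. So (c) and (d) follow from Lemma \ref{lin}.
\end{proof}

\subsection{Proof of Theorem \ref{connes}}

(i) Let $\nu(l)$ be the multiplicity of $l$ as a root of $b$. Propositions \ref{low} and \ref{up} for $j=1$ give
$$
\rho-\nu(0)\le\rk P_0\le g(4p)-r\le e-\sum_{l\ge0}\nu(l).
$$
Hence $e=\rho$, $\nu(l)=0$ for $l\ge1$, and $\rk P_0=\rho-\nu(0)$. It remains to show that $\nu(0)=0$.

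Take $j=2$, and let $\kappa$ be the number of generators of $F^{4p+2}/F^{4p+4}$. The same propositions give
$$
2\rho-\nu(0)+\sigma\le g(8p)-r\le2(\rho-\nu(0))+\sigma+\kappa,
$$
so $\kappa\ge\nu(0)$. Let $H\subset HH_2(Y)$ be the saturation of $\im P_p$. Since $e=\rho$, it contains $\im P_0$ and $\im P'$. The length of $H/\im P_p$ is at most the valuation of $b(p)$, which is $\nu(0)$. Since $P_p\equiv P_0$ modulo $p$, this module needs at least $\nu(0)$ generators. So it is killed by $p$. By \eqref{hyp} and Lemma \ref{per},
$$
\eta^p\Cyc_{4p+2}\subset H\cap(\im P_0+pHH_2)=\im P_0+pH=\im P_p.
$$
Thus $\kappa=0$, and (i) is proved.

(ii) Let $O$ be the localization of $\C[x]$ at $0$. By (i) and Lemma \ref{lin}, for odd $i\ge1$ the rank of $\partial_1(x):T_i\to T_{i+1}$ does not drop at $x=0$. So its image over $O$ is a direct summand. By Corollary \ref{short} and the absence of generic isolated points, this image contains the leading term of every cycle in $\prod_{a\ge0}(T_{i+1+2a}\otimes O)$. Subtracting boundaries successively, we see that every such cycle is the boundary of an element of $\prod_{a\ge0}(T_{i+2a}\otimes O)$.

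Let $y\in HH_i$, with $i$ odd and $By=0$. Lift $y$ to $y(x)\in\ker\partial_1(x)$. The cycle $\partial(x)y(x)$ starts in degree $i+3$, so it is the boundary of an element starting in degree $i+2$. Hence $y\in\Cyc_i$. By \eqref{good}, $I(y)=0$.

We now show by induction on $i$ that $B$ is injective on $HC_i$. Let $c\in HC_i$ and $Bc=0$. Since $BSc=0$, the induction assumption gives $Sc=0$. So $c=I(y)$ with $By=0$, and thus $c=0$. It follows that $S$ vanishes on odd cyclic homology, so $I$ is surjective. \qed

\section{Relation to potentials}

\subsection{The results}

For a finite quiver $Q$, a \emph{potential} is a formal linear combination $W$ of cycles, taken up to rotation. Its Jacobian algebra $\Jac(W)$ is the quotient of the completed path algebra by the closed ideal generated by the cyclic derivatives $\partial_aW$. We require the cycles in $W$ to have length $\ge2$, but allow cycles of length $1$ in deformations of $W$.

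\begin{theorem}\label{jac}
The algebra $A$ is isomorphic to $\Jac(W)$ for some potential $W$.
\end{theorem}

Fix any such $W$. Let $c_1,\dots,c_d$ be cycles which form a basis of $A/([A,A]+R)$, and set
$$
A_u=\Jac\Bigl(W+\sum u_kc_k\Bigr),
$$
an algebra over $\C[[u_1,\dots,u_d]]$.

\begin{theorem}\label{versal}
(i) $A_u$ is a symmetric deformation of $A$ of period four. The modules $HC_i(A_u)$ are free and commute with base change.

(ii) Every symmetric deformation of $A$ is obtained from $A_u$ by base change.
\end{theorem}

The center of a symmetric algebra is the dual of $HC_0$. So Theorem \ref{versal} implies Theorem \ref{main}.

\begin{corollary}\label{ss}
Suppose that some symmetric deformation of $A$ over $\C[[\eps]]$ has a semisimple geometric generic fiber, with $N$ simple factors. Then $\dim Z=\dim A/[A,A]=N$, and $HC_i(A)=0$ for odd $i$.
\end{corollary}

For example, the algebra $A^\mu$ of \cite{ELR} is the Jacobian algebra of the potential
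$$
\Bigl(\sum_iz_i\Bigr)\sum_{a}[a,a^*]-\frac12\sum_i\mu_iz_i^2
$$
on the double of a Dynkin quiver, with a loop $z_i$ added at each vertex. It is symmetric for the weights $\mu$ considered there. Adding $-\eps\sum\lambda_iz_i$ to the potential gives the deformation of \cite{ER}, whose simple factors for generic $\lambda$ are labeled by positive roots. It is symmetric by Proposition \ref{arc} below. So Corollary \ref{ss} contains \cite[Theorem 3.1(i)]{ELR}. A different case-free proof of that theorem is given in \cite{KP}.

{\bf Remark.} The symmetry of the deformation cannot be dropped: the nonperiodic algebras of \cite{En} are deformations of the symmetric Jacobian algebra of the Markov quiver (see \cite{BHS}). Also, Theorem \ref{jac} fails in characteristic $p>2$, for the algebra with one generator $x$ and the relation $x^{p-1}=0$ \cite{La2}.

\subsection{Proof of Theorem \ref{jac}}

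By Proposition \ref{eta} and Theorem \ref{connes}(ii), the $Z$-module $HH_3(A)$ has a generator of the form $B\omega$, where $\omega$ is a reduced cyclic homology class of degree $2$. We extract a potential from $\omega$ by the method of \cite{KS,VdB}.

Let $G=(\widehat T_R(V_0\oplus V_1\oplus\cdots),d)$ be the minimal complete free dg resolution of $A$, with $V_i$ in homological degree $i$. Thus $V_0$ is spanned by the arrows $a$ of the quiver of $A$, and $V_1$ corresponds to the relations. The minimal bimodule resolution of $A$ has terms $K_0=A\otimes_RA$ and $K_{i+1}=A\otimes_RV_i\otimes_RA$. Reduced cyclic homology is the homology of the complex of cyclic words of positive length in $G$, and $B$ sends a cyclic word $w$ to $\sum_v\partial_vw\otimes v$, where $v$ runs over the generators (see \cite{VdB}).

Since $A^e$ is symmetric, the functor $\Hom_{A^e}(-,A^e)$ is exact and preserves $A$. So the dual of the complex $K_3\to K_2\to K_1\to K_0$ is again the beginning of the minimal resolution of $A$. It follows that $V_2$ has a basis consisting of one loop $t_i$ at each vertex. Also, the augmentation of the dual complex defines a class $\sum y_i\otimes t_i\in HH_3(A)$ in which each $y_i$ is invertible in $e_iAe_i$. This class is a multiple of $B\omega$. Therefore $\omega$ is represented by an element $t\in\bigoplus e_iGe_i$ of degree $2$, whose linear part contains each $t_i$ with a nonzero coefficient.

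The element $dt$ has degree $1$ and vanishes as a cyclic word. Any word of degree $1$ can be rotated, by moving only arrows, until it begins with its letter from $V_1$. Hence $dt=\sum_a[a,q_a]$ for some $q_a\in G$ of degree $1$. The linear parts of the $q_a$ give the map $K_3\to K_2$ modulo the square of the radical. The dual map is the first differential of a minimal resolution of $A$, so it induces an isomorphism $V_1^\vee\to J/J^2$. Thus the linear parts of the $q_a$ form a basis of $V_1$, and the elements $dq_a$ are defining relations for $A$.

Finally, $d^2t=0$ gives $\sum a\,dq_a=\sum(dq_a)\,a$. So the tensor $\sum a\,dq_a$ is invariant under rotation. Dividing its component of length $n$ by $n$, we get a potential $W$ with $\partial_aW=dq_a$. \qed

\subsection{Deformations of the potential}\label{gin}

We recall some properties of the completed Ginzburg dg algebra $\Gamma$ of $W$ \cite{Gi,VdB}. It has generators $a,a^*,t_i$ of degrees $0,1,2$, with $da^*=\partial_aW$ and $\sum dt_i=\sum[a,a^*]$. The complex $K=A\otimes^L_\Gamma A$ is a self-dual complex of projective bimodules in degrees $0,\dots,3$, with $H_0(K)=A$, $H_1(K)=0$ and $H_2(K)=H_1(\Gamma)$. As $A$ is symmetric, self-duality gives $H_2(K)=0$ and $H_3(K)\cong A$.

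Since $H_1(\Gamma)=0$, any deformation of $W$ gives a flat deformation $\cA$ of $A$. If $\cA$ is symmetric, then its complex $K$ defines a periodicity class, by the same argument. The self-duality of $K$ is the cap product with the class $\Omega=B(\sum t_i)\in HH_3(\cA)$. So $y\mapsto y\Omega$ gives isomorphisms $HH^1\to HH_2$ and $HH^2\to HH_1$, and a surjection $HH^0\to HH_3$. Explicitly, a derivation $\xi$ goes to $\pm\sum\xi(a)\otimes a^*$, and the class of the first order deformation $W+\eps c$ goes to $\pm Bc$.

\begin{lemma}\label{char}
Every character of $A$ extends to a trace on any deformation $\cA$ of $A$ over $O_m$.
\end{lemma}

\begin{proof}
The algebra $\cA$ is defined by deformations of the relations $\partial_aW$. Kill all vertices except $i$, and make the loops at $i$ commute. We get a commutative algebra with as many relations as variables, which is Artinian modulo $\eps$. So it is a complete intersection, finite and free over $O_m$. The trace of its regular representation, divided by its rank, extends the character of the $i$-th simple module.
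\end{proof}

\subsection{The Connes operator in a family}

Let $W_\eps$ be a deformation of $W$ over $\C[[\eps]]$, and let $A_m$ be its Jacobian algebra over $O_m$. We use the following standard facts about a bounded below complex $C$ of finite free $O_m$-modules, or its dual.
\begin{enumerate}
\item[(N1)] A submodule of $H_i(C)$ which maps onto $H_i(C/\eps)$ is equal to $H_i(C)$.
\item[(N2)] One has $\dim H_i(C)\le m\dim H_i(C/\eps)$. Equality means that in a minimal model of $C$, both differentials adjacent to degree $i$ vanish.
\end{enumerate}

\begin{proposition}\label{fam}
Suppose that $HH_0(A_m)$ is free over $O_m$. Then

(i) all $HC_i(A_m)$ are free and commute with base change;

(ii) $\eta$ lifts to a periodicity class of $A_m$ with $[\eta,\eta]=0$, for which $P_0$ and $P'$ have the same kernel and the same image.
\end{proposition}

\begin{proof}
By assumption, all traces lift to $A_m$. So $A_m$ is symmetric, it has period four, and all central elements lift to it. The same is true with any smaller $m$.

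{\bf Step 1: condition \eqref{hyp}.} The groups $HH_{4l+3}(A)=\eta^{-l}Z\Omega$ and $HH_{4l+4}(A)^\vee=\eta^{l+1}HH_0(A)^\vee$ lift to $A_m$. By Theorem \ref{connes}(ii) and (N1), the maps
$$
HH_{4l+3}\to HC_{4l+3},\qquad HH_{4l+4}^\vee\to HC_{4l+3}^\vee
$$
are surjective for $A_m$. Since duality over $O_m$ is exact, the maps $S$ into and out of $HC_{4l+3}(A_m)$ vanish. So $S$ vanishes on all odd cyclic homology, i.e. Theorem \ref{connes}(ii) holds for $A_m$.

Further, $R\otimes O_m\to A_m$ is an isomorphism on $HP_*$, because it is so modulo $\eps$. It is injective on $HH_0$, by freeness. Hence $HP_i\to HC_{i-2}$ is injective for even $i>0$, so $HC_{i-1}\to HC_i^-$ is surjective. This proves \eqref{hyp}.

{\bf Step 2: the class $\eta$.} Let $\tau$ be a nondegenerate trace of $A$ vanishing on $R$. We lift $\tau,\eta$ to $A_m$ so that $B(\eta^l\tau)=0$ for $l=1,2$; by \eqref{calc}, this gives $[\eta,\eta]=0$. Suppose this is done for $A_{m-1}$, and take any lifts to $A_m$. (The class $\eta$ lifts, since two periodicity classes differ by a central unit.)

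The image of $\eta^l\tau$ in $HC_{4l-1}^\vee$ vanishes for $A_{m-1}$, because by Step 1 this group embeds into $HH_{4l-1}^\vee$. So for $A_m$ it comes from $\eps^{m-1}HC_{4l-1}(A)^\vee$. Thus there are traces $f_l$ on $A$ such that $B(\eta^l\tau-\eps^{m-1}\eta^lf_l)=0$. Find a trace $f$ and $z\in Z$ with $f_l=f+lz\tau$ for $l=1,2$. Then $\tau-\eps^{m-1}f$ and $(1-\eps^{m-1}z)\eta$ are the required lifts.

Now Subsection \ref{red} applies to $A_m$. We mark the objects attached to $A_m$ by the subscript $m$, and leave those attached to $A$ unmarked.

{\bf Step 3: the inequality $g_m(n+2m^2)\ge m\,g(n)$.} This is a filtered form of the nil-invariance argument of \cite{Go}. Let $O=\Z_p[\eps]/(\eps^m)$. Take the Hochschild complex of $A_m$ over $\Z_p$ (rather than over $O$), with its $\eps$-adic filtration, and let $X$ be its quotient by the $m$-th step. The graded piece $X_w$, $w<m$, is the part of weight $w$ in $C(A[\eps])$. So $X_0=Y$. For $w>0$, by the K\"unneth formula, $X_w$ is equivalent to the tensor product of $Y$ with the mixed complex $\eps^w\mapsto w\eps^{w-1}d\eps$. Since $w$ is invertible, $S$ acts by zero on $HC^-_*(X_w)$.

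We have surjections $X\otimes O\to Y\otimes O$ and $X\otimes O\to Y_m$, which both reduce modulo $\eps$ to $X\to Y$. So their kernels are extensions of $m(m-1)$ complexes $X_w$, $w>0$, and the negative cyclic homology of these kernels is killed by $S^{m^2}$. Thus both maps are isomorphisms on $HP_0$, and the resulting isomorphism $HP_0(Y_m)\cong HP_0(Y)\otimes O$ takes $F_m^{n+2m^2}$ into $F^n\otimes O$. The inequality follows.

{\bf Step 4: comparison of the bounds.} By Step 3, Theorem \ref{connes}(i), and Propositions \ref{low} and \ref{up}, for every $j$ and suitable $p$,
$$
m(j-1)(\rho+\sigma)\le g_m(4(j+1)p)\le\dim HH_0(A_m)+(j+1)(e_m+\sigma_m).
$$
Hence $e_m+\sigma_m\ge m(\rho+\sigma)$. On the other hand, by Step 1, the rank of $B$ on $HH_i(A_m)$ for odd $i$ is $\dim HC_i(A_m)$. So by (N2), $e_m\le\rho_m\le m\rho$ and $\sigma_m\le m\sigma$. Therefore
$$
e_m=\rho_m=m\rho,\qquad \sigma_m=m\sigma.
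$$

It follows that for large $l$ the image of $P_l$ is the module $H=\im P'$, and by (N2) it is free of rank $\rho$ and reduces modulo $\eps$ to the corresponding space for $A$. Fix such an $l$, and choose $y_1,\dots,y_\rho\in HH_1(A_m)$ whose images under $P_l$ form a basis of $H$. By Theorem \ref{connes}(i), for any $l'\ge0$ the elements $P_{l'}y_k\in H$ still form a basis modulo $\eps$. So $P_{l'}$ has rank $m\rho$. This proves (ii). It also shows that equality holds in (N2) for the cyclic complex in all odd degrees. So the differential of its minimal model is zero, which is (i).
\end{proof}

\subsection{Flatness of the trace space}

\begin{proposition}\label{arc}
$HH_0(A_m)$ is free over $O_m$ for all $m$.
\end{proposition}

\begin{proof}
Assume this for $m$. We must show that the map $\eps^m:HH_0(A)\to HH_0(A_{m+1})$ is injective. Let $o$ be a combination of cyclic words representing an element of the kernel. Then
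\begin{equation}\label{xi}
\xi(W_\eps)=\eps^mo
\end{equation}
in the space of cyclic words over $O_{m+1}$, where $\xi$ is a derivation of the completed path algebra which kills $R$ and $\eps$.

Modulo $\eps^m$, $\xi$ preserves $W_\eps$, so it induces a derivation of $A_m$. Moreover, $\sum\xi(a)a^*$ is a cycle in the complex of cyclic words of the Ginzburg algebra, and $B$ takes its class to $\pm\xi\Omega$. Thus $\xi\Omega\in B(HC_1)=\im P_0$. By Proposition \ref{fam}(ii), $\xi\Omega=P'(\delta\Omega)$ for some $\delta\in HH^2(A_m)$. Since $B\Omega=0$, Lemma \ref{lin} gives $L_\eta\eta^{-1}\Omega=0$. So by \eqref{calc},
\begin{equation}\label{Pprime}
P'(\delta\Omega)=\pm[\eta,\delta]\,\eta^{-1}\Omega.
\end{equation}
As $HH^5=\eta HH^1$ and $HH^1\cong HH_2$, we conclude that $\eta\xi=\pm[\eta,\delta]$.

Let $c\in HH_0(A_m)$ and $v=\eta^{-1}Bc\in HH_5$. Since $Bc\in\ker P_0=\ker P'$, we have $L_\eta v=0$. Hence
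$$
\xi(c)=\pm\xi Bc=\pm[\eta,\delta]v=\pm L_\eta(\delta v)\in L_\eta(HH_3)=\eta B(HH_3).
$$
Now differentiate \eqref{xi} with respect to $\eps$. The term $\frac{d\xi}{d\eps}(W_\eps)$ is zero in $HH_0(A_m)$, so in this group
$$
m\eps^{m-1}o=\xi(dW_\eps/d\eps)\in\eta B(HH_3(A_m)).
$$
The last module is isomorphic to $HC_3(A_m)$, so it is free. Therefore $\eps^{m-1}o$, being killed by $\eps$, is divisible in it by $\eps^{m-1}$. Since $HH_0(A_m)$ is free, it follows that $o\in\eta B(HH_3(A))$. So $o\in R$, by Proposition \ref{eta}. But by Lemma \ref{char} for $A_{m+1}$, all characters vanish on $o$. Thus $o=0$ in $HH_0(A)$.
\end{proof}

\subsection{Proof of Theorem \ref{versal}}

(i) By Subsection \ref{gin}, $A_u$ is a deformation of $A$. By Propositions \ref{arc} and \ref{fam}(i), the differential in a minimal model of its cyclic complex vanishes along every formal arc. So it is zero, and all $HC_i(A_u)$ are free and commute with base change. In particular all traces of $A$ extend to $A_u$. So $A_u$ is symmetric, and hence has period four.

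(ii) Let $\tau$ be a nondegenerate trace on $A$. The deformations of the pair $(A,\tau)$ have a miniversal base $\mathcal M$. By (i), the algebra $A_u$ together with all extensions of $\tau$ to it forms a deformation of this pair over a smooth formal scheme $\mathcal M'$. If the classifying map $\mathcal M'\to\mathcal M$ is surjective on tangent spaces, then $\mathcal M$ is smooth and the map has a section. As $\tau$ is arbitrary, this implies (ii). So it suffices to show that every symmetric first order deformation of $A$ comes from a deformation of $W$.

Let $\delta\in HH^2(A)$ be the class of such a deformation. By Lemma \ref{char}, some nondegenerate trace $\tau$ vanishing on $R$ extends to it. This means that $B(\delta\tau)=0$, i.e. $\delta\tau$ annihilates $\im P_0$. By Theorem \ref{connes}(i), $\im P_0=\im P'=L_\eta(HH_5)$, so $L_\eta(\delta\tau)=0$. Also $L_\eta\tau=0$, by Proposition \ref{eta}. Hence $[\eta,\delta]=0$, and \eqref{Pprime} gives $P'(\delta\Omega)=0$. By both parts of Theorem \ref{connes},
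$$
\delta\Omega\in\ker P'=\ker P_0=B(HH_0).
$$
Since $B$ kills $R$, we get $\delta\Omega=Bc$, where $c$ is a linear combination of $c_1,\dots,c_d$. So $\delta$ is the class of the deformation $W\pm\eps c$. This proves Theorem \ref{versal}, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{WAK}

\bibitem[Bi]{Bi} S. Bi, \emph{Semisimple deformations of contraction algebras for smooth threefold flops}, arXiv:2611.12490.

\bibitem[BHS]{BHS} G. Bobi\'nski, C. Hartung, J. Schr\"oer, \emph{E-symmetric algebras II}, arXiv:2611.13889.

\bibitem[Bo]{Bo} R. Bocklandt, \emph{Graded Calabi Yau algebras of dimension 3}, J. Pure Appl. Algebra 212 (2008).

\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. 14 (1976).

\bibitem[DI]{DI} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

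\bibitem[DTT]{DTT} V. Dolgushev, D. Tamarkin, B. Tsygan, \emph{Formality of the homotopy calculus algebra of Hochschild (co)chains}, arXiv:0807.5117.

\bibitem[En]{En} H. Enomoto, \emph{A counterexample to the periodicity conjecture for finite-dimensional algebras}, arXiv:2609.09732.

\bibitem[ES]{ES} K. Erdmann, A. Skowro\'nski, \emph{Weighted surface algebras}, J. Algebra 505 (2018).

\bibitem[ELR]{ELR} P. Etingof, F. Latour, E. Rains, \emph{On central extensions of preprojective algebras}, J. Algebra 313 (2007).

\bibitem[ER]{ER} P. Etingof, E. Rains, \emph{Central extensions of preprojective algebras, the quantum Heisenberg algebra, and 2-dimensional complex reflection groups}, J. Algebra 299 (2006).

\bibitem[Gi]{Gi} V. Ginzburg, \emph{Calabi--Yau algebras}, arXiv:math/0612139.

\bibitem[Go]{Go} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology 24 (1985).

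\bibitem[HT]{HT} Z. Hua, Y. Toda, \emph{Contraction algebra and invariants of singularities}, arXiv:1601.04881.

\bibitem[JM]{JM} G. Jasso, F. Muro, \emph{The derived Auslander--Iyama correspondence II: bimodule Calabi--Yau structures}, arXiv:2509.22625.

\bibitem[JS]{JS} J. Jelisiejew, A. Smoktunowicz, \emph{On a conjecture by Michael Wemyss regarding the calculation of GV invariants}, arXiv:2602.05919.

\bibitem[Ka]{Ka} D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. 4 (2008).

\bibitem[KP]{KP} J. Karmazyn, S. Pan, \emph{Centres and semisimple deformations of contraction algebras}, arXiv:2611.09220.

\bibitem[Ke]{Ke} B. Keller, \emph{On the cyclic homology of exact categories}, J. Pure Appl. Algebra 136 (1999).

\bibitem[KL]{KL} B. Keller, J. Liu, \emph{Calabi--Yau structures on Drinfeld quotients and Amiot's conjecture}, preprint, 2023.

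\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry}, Lecture Notes in Phys. 757, Springer, 2009.

\bibitem[KMN]{KMN} A. Krause, J. McCandless, T. Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.

\bibitem[La1]{La1} S. Ladkani, \emph{From groups to clusters}, arXiv:1608.00321.

\bibitem[La2]{La2} S. Ladkani, \emph{2-CY-tilted algebras that are not Jacobian}, arXiv:1403.6814.

\bibitem[Ma]{Ma} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020).

\bibitem[NS]{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[PVV]{PVV} A. Petrov, D. Vaintrob, V. Vologodsky, \emph{The Gauss--Manin connection on the periodic cyclic homology}, Selecta Math. 24 (2018).

\bibitem[Ra]{Ra} Z. Ran, \emph{Deformations of manifolds with torsion or negative canonical bundle}, J. Algebraic Geom. 1 (1992).

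\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Calabi--Yau algebras and superpotentials}, Selecta Math. 21 (2015).

\bibitem[WAK]{WAK} Y. Wang, U. Arunachalam, B. Keller, \emph{On the Hochschild homology of singularity categories}, C. R. Math. Acad. Sci. Paris 360 (2022).

\end{thebibliography}

\end{document}
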